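\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumitem,hyperref}

\title{Ruelle resonance expansions for almost every Anosov flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\n}[1]{\left\| #1 \right\|}
\newcommand{\brac}[1]{\left\langle #1 \right\rangle}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bX}{\mathbf{X}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
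\DeclareMathOperator{\res}{Res}

\begin{document}

\maketitle

\begin{abstract}
We prove that, after an arbitrarily small random time change, the correlations of a transitive Anosov flow have an absolutely convergent expansion over the Ruelle resonances, with a remainder that decays at any prescribed exponential rate. The same holds for a fixed flow and a random equilibrium state. We assume no contact structure, no pinching and no bound on the dimension. For a $C^\infty$ perturbation, one of the two observables must lie in a regularity class chosen in advance, for instance a Gevrey class. For a finitely differentiable perturbation, all smooth observables are allowed, and the rate is proportional to the number of derivatives. The proof converts an upper bound on the number of resonances into a bound on the resolvent.
\end{abstract}

\section{Introduction}

Let $\phi = (\phi_t)_{t \in \mathbb{R}}$ be a transitive $C^\infty$ Anosov flow, with generator $X$, on a closed connected Riemannian manifold $M$ of dimension $n$. For $f,g \in C^\infty(M)$, consider the correlation function
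\[
\mathcal{C}(t) = \int_M (f \circ \phi_t)\, g \,\dd x .
\]
Its Laplace transform continues meromorphically to $\mathbb{C}$ \cite{BL07,FS11}. The poles lie in a discrete set that does not depend on $f$ and $g$, the set of \emph{Ruelle resonances}. Resonances were introduced \cite{Pol85,Rue86} in order to describe $\mathcal{C}(t)$ for large $t$. One would like to know that, for every $A>0$,
\begin{equation}\label{eq:expansion}
\mathcal{C}(t) = \sum_{\substack{\lambda \textup{ resonance} \\ \re \lambda > -A}} c_\lambda e^{\lambda t} + \cO(e^{-At}), \qquad t \geq 0,
\end{equation}
where $c_\lambda$ may have to be a polynomial in $t$ at a multiple pole.

For an Anosov diffeomorphism, the analogue of \eqref{eq:expansion} is a finite sum and follows from quasi-compactness. For a flow, there are infinitely many resonances in $\{\re \lambda > -A\}$ when $A$ is large \cite{JZ17,JT23}. The meromorphic continuation then gives neither the convergence of the sum nor the size of the remainder. J\'ez\'equel points out the difficulty of this question at the beginning of \cite{Jez26a}, before turning to the number of resonances. The obstacle is that $X$ is far from normal on the spaces where resonances are eigenvalues. The determinant estimates used to count resonances only bound the resolvent by $\exp(|z|^C)$ away from its poles, and they do not control individual residues.

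Three kinds of results towards \eqref{eq:expansion} are known. Algebraic flows can be studied through representation theory \cite{Rat87,DFG15}. Estimates of Dolgopyat's type give \eqref{eq:expansion} for small values of $A$, for which the sum is finite \cite{Dol98,Liv04,Tsu10,NZ15,TZ23}. The closest results to ours are those of Faure and Tsujii on contact Anosov flows \cite{FT13,FT21}, see also \cite{CG21}. Under a pinching condition, they bound the resolvent between bands of resonances and obtain an expansion over the first band \cite[Corollary 5.4]{FT13}. This method stops where the bands start to overlap. To our knowledge, no mixing Anosov flow outside the algebraic setting was known to satisfy \eqref{eq:expansion} for all $A$.

We prove that \eqref{eq:expansion} is the typical behaviour. Let $(e_j)_{j \geq 1}$ be a real orthonormal basis of eigenfunctions of the Laplacian, ordered by increasing eigenvalue. Let $(\epsilon_j)_{j \geq 1}$ be a non-increasing sequence of positive numbers with
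\begin{equation}\label{eq:small}
\sum_{j \geq 1} \epsilon_j \n{e_j}_\infty \leq \frac12 ,
\end{equation}
and let $\omega = (\omega_j)_{j \geq 1}$ be independent random variables, uniform on $[-1,1]$. Fix a $2$-Gevrey function $\chi \geq 0$ supported in $[0,1]$ with integral $1$, and put
\[
\eta = \sum_{j \geq 1} \epsilon_j \omega_j e_j, \qquad \bar\eta = \int \chi(t)\, \eta \circ \phi_t \,\dd t .
\]
Let $\phi^\omega$ be the flow generated by $(1+\bar\eta)^{-1}X$. It is conjugate to the flow of $(1+\eta)^{-1} X$. The averaging only serves to keep a given observable regular along the new flow.

We say that a correlation function has an \emph{expansion of depth $A$} if \eqref{eq:expansion} holds with complex numbers $c_\lambda$ that decay faster than any power of $|\lambda|$. The number of resonances in a strip grows polynomially, so the series then converges absolutely and uniformly.

\begin{theorem}\label{theorem:time_change}
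Let $\phi$ be a transitive $C^\infty$ Anosov flow. Consider one of the following situations, where $\epsilon_0>0$ is any number such that \eqref{eq:small} holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The set $\mathcal{F}$ is a countable union of bounded subsets of $C^\infty(M)$, and $\epsilon_j = \epsilon_0 j^{-\kappa_j}$, where $\kappa_j \geq 0$ increases to $+\infty$ slowly enough (depending on $\phi$ and $\mathcal{F}$). The number $A>0$ is arbitrary.
\item The manifold, the metric and $\phi$ are $s$-Gevrey, $\mathcal{F}$ is the set of $s$-Gevrey functions, and $\epsilon_j = \epsilon_0 \exp(-j^\alpha)$, where $\alpha>0$ is small enough (depending on $\phi$ and $s$). The number $A>0$ is arbitrary.
\item We have $\mathcal{F} = C^\infty(M)$ and $\epsilon_j = \epsilon_0 j^{-\alpha}$, where $\alpha \geq C_\phi(1+A)$ for a constant $C_\phi$ that depends only on $\phi$ and the metric.
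\end{enumerate}
Then, almost surely, the following holds for all $f \in \mathcal{F}$ and all $g \in C^\infty(M)$. If $\mu$ is the Riemannian volume or the SRB measure of $\phi^\omega$, then $\int (f \circ \phi_t^\omega)\, g\, \dd\mu$ has an expansion of depth $A$ over the resonances of $\phi^\omega$.
\end{theorem}

One may also keep the flow and perturb the measure. Let $\psi$ be the infinitesimal unstable Jacobian of $\phi$. For a real $C^1$ function $V$, let $\mu_V$ and $\lambda_V$ be the equilibrium state and the pressure of $V - \psi$. The next result applies, for instance, to the geodesic flow of every closed negatively curved manifold.

\begin{theorem}\label{theorem:gibbs}
Let $V_0 \in C^\infty(M,\mathbb{R})$ and $V = V_0 + \eta$. Consider one of the situations of Theorem \ref{theorem:time_change}, with $C_\phi$ depending also on $V_0$. Then, almost surely, for all $f \in \mathcal{F}$ and $g \in C^\infty(M)$, the function $\int (f \circ \phi_t)\, g\, \dd\mu_V$ has an expansion of depth $A$ over the resonances of $X + V - \lambda_V$.
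\end{theorem}

Both statements come from a bound on the resolvent and on each spectral projector (Theorem \ref{theorem:resolvent}). This bound is polynomial in case (c), and as close to polynomial as we wish in case (a).

\begin{remark}
In case (a), the flow $\phi^\omega$ is $C^\infty$ and tends to $\phi$ as $\epsilon_0 \to 0$. One may take for $\mathcal{F}$ any Denjoy--Carleman class, or the union of all Gevrey classes. Hence, for each such class, flows that have expansions of every depth are dense among transitive Anosov flows. In case (b), the theorem of elliptic iterates \cite[Chapter 8]{LM73} shows that $\phi^\omega$ is Gevrey, of index $\max(s,1/(n\alpha))$. Our flows then belong to the class studied in \cite{Jez26a}. In case (c), the flow $\phi^\omega$ is $C^k$ for $k < n(\alpha-2)$, and its resonances are defined in a half-plane that contains $\{\re z \geq -A\}$.
\end{remark}

\begin{remark}
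We do not know whether \eqref{eq:expansion} holds for \emph{every} transitive Anosov flow. We also do not obtain a $C^\infty$ perturbation that works for all $f \in C^\infty(M)$ at once: in (a) the law of the perturbation depends on $\mathcal{F}$, and in (c) the perturbation has finite regularity.
\end{remark}

\subsection*{Strategy of proof}

Time changes and potentials both lead to operators of the form $W - X$. Here $W$ is a complex function with bounded real part, whose derivatives have size $E \approx |z|$. We attach to $W - X$ a holomorphic determinant $F(W)$ with $\log|F| \leq E^C$. This amounts to a crude count of resonances, which is however uniform under complex perturbations of $W$. It implies that the \emph{logarithmic derivatives} of $F$ with respect to the $\omega_j$ are polynomially bounded for most $\omega$.

The derivative of $\log F$ in the direction $V$ is a regularized trace of $V(W-X)^{-1}$. It only sees the diagonal of the kernel of the resolvent. The main step (Lemma \ref{lemma:key}) is a deterministic inequality: the diagonal controls the whole resolvent, with a polynomial loss. To see why, suppose that $\phi$ preserves $\dd x$. A long time average of the flow is close to the projector on constants. After multiplying it on both sides by functions $a$ and $b$, we get an approximation of the rank one operator $u \mapsto a \int bu\,\dd x$. On the other hand, the flow acts on solutions of $(W-X)u = 0$ as a multiplication. So every smooth rank one operator is close to a multiplication operator, modulo $W-X$. Averaging over times of order $\log E$ is enough, and this keeps the cost polynomial. In the dissipative case we use two averages, related to the SRB measures of $\phi$ and of the reversed flow. No mixing is needed.

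Several ingredients have antecedents. Randomness is known to improve the resolvents of non-normal matrices and elliptic operators, see \cite{BKMS21,Sjo09}. Fractional moments of resolvents go back to \cite{AM93}. Holomorphic dependence of determinants on parameters is used in \cite{Chr05,BN19,Jez22} to prove generic lower bounds on the number of resonances. The diagonals of spectral projectors are the invariant Ruelle distributions of \cite{GHW21}. First variations are used in \cite{CDDP22,Jez26b} to prove generic properties of finitely many resonances at a time. In our problem, all the resonances in a strip must be controlled together.

\subsection*{Structure of the paper}

Background material and the detailed statements, Theorems \ref{theorem:resolvent} and \ref{theorem:expansion}, are in \S\ref{section:preliminaries}. In \S\ref{section:determinant}, we construct the determinant and reduce Theorem \ref{theorem:resolvent} to Lemma \ref{lemma:key}. That lemma is proved in \S\ref{section:key}. In \S\ref{section:expansion}, we deduce the expansions. Appendix \ref{appendix} contains the estimates on holomorphic functions.

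\section{Preliminaries}\label{section:preliminaries}

A constant is called \emph{structural} if it depends only on $\phi$ and on the metric. The letter $C$ denotes constants that need not be structural and may change from line to line.

We normalize $\dd x$ to have mass $1$. We write $\brac{u,v} = \int uv \,\dd x$ for the bilinear pairing and $(u,v) = \brac{u,\bar v}$. Let $\Lambda = (1+\Delta)^{1/2}$, with $\Delta \geq 0$, and write $\Lambda e_j = \nu_j e_j$. The norm of $H^k$ is $\n{u}_k = \|\Lambda^k u\|_{L^2}$. By Weyl's law and Sobolev embedding,
\begin{equation}\label{eq:weyl}
\nu_j \asymp j^{1/n}, \qquad \n{e_j}_{C^k} \leq C_k \nu_j^{k+n}.
\end{equation}

\subsection{Anosov flows and equilibrium states}

For a function $w$, put $I_t w = \int_0^t w \circ \phi_{t'} \,\dd t'$. Thus $\Jac \phi_t = \exp(I_t \Div X)$. There is a structural $\varkappa > 0$ such that $\n{b \circ \phi_t}_{C^k} \leq C_k e^{\varkappa k t} \n{b}_{C^k}$ for all $k \in \mathbb{N}$ and $t \geq 0$. By the chain rule, for complex functions $W,b \in C^k(M)$,
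\begin{equation}\label{eq:growth}
\n{e^{I_t W}\, b \circ \phi_t}_{C^k} \leq C_k\, e^{(\sup \re W + \varkappa k)t}\,(1 + \n{W}_{C^k})^k \n{b}_{C^k}.
\end{equation}

We use the following classical facts, see \cite{BR75} and \cite[Chapters 4 and 7]{FH19}. The measure $\mu_V$ is ergodic and $|\lambda_V| \leq \n{V}_\infty$. For $V = 0$ we get the SRB measure $\mu_+$. If $f$ is continuous, then $t^{-1}I_t f \to \mu_+(f)$ Lebesgue almost everywhere. We write $\mu_-$ for the SRB measure of the reversed flow. Finally, let $B_t(x,\delta)$ be the Bowen ball of length $t$ and small fixed radius $\delta$. Uniformly in $x \in M$ and $t \geq 0$, we have
\[
\mu_V(B_t(x,\delta)) \asymp e^{I_t(V-\psi)(x) - \lambda_V t}, \qquad \operatorname{vol}(B_t(x,\delta)) \asymp e^{-I_t\psi(x)},
\]
and $I_t w$ has bounded oscillation on $B_t(x,\delta)$ for each H\"older function $w$.

Take a maximal $(t,2\delta)$-separated set. The Bowen balls of radius $\delta$ around its points are disjoint, and those of radius $2\delta$ cover $M$. Summing over these balls gives, uniformly in $t \geq 0$,
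\begin{equation}\label{eq:comparison}
\int_M h \,\dd\mu_V \asymp \int_M h\, e^{I_tV - \lambda_V t}\,\dd x \qquad \textup{for } h = |e^{I_t w}| \textup{ and for } h = 1 + |I_t w| .
\end{equation}

\subsection{Anisotropic Sobolev spaces}

Let $p(x,\xi) = \xi(X(x))$. We apply \cite[Lemma 1.2]{FS11} to the reversed flow. It gives a smooth function $G = \mathfrak{m} \log\brac{\mathfrak{f}}$ on $T^*M$, where $|\mathfrak m| \leq 1$ and where, for $|\xi| \geq 1$, the functions $\mathfrak{m}$ and $\mathfrak{f} > 0$ are homogeneous of degrees $0$ and $1$. There is a structural $c > 0$ such that, for $|\xi|$ large,
\begin{equation}\label{eq:escape}
H_p G \geq 0 \textup{ everywhere}, \qquad H_p G \geq 4c \textup{ where } |p| \leq c|\xi| .
\end{equation}

Let $N$ be an integer with $N \geq n \geq 3$ and $cN \geq 2\n{\Div X}_\infty + 4$. We use the calculus of operators of variable order and of type $(\rho,1-\rho)$, with $\rho<1$ close to $1$ \cite[Appendix]{FRS08}. There is an invertible pseudodifferential operator $\Theta$ with principal symbol $e^{NG}$, and $\Theta^{\pm 1}$ has order $\pm N \mathfrak{m}$. Put $\cH = \cH_N = \Theta^{-1}L^2$, with norm $\n{\Theta u}_{L^2}$. Then $H^N \subseteq \cH \subseteq H^{-N}$, and
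\begin{equation}\label{eq:conjugation}
\Theta X \Theta^{-1} = X - B, \qquad B - N \operatorname{Op}(H_pG) \textup{ has order at most } -\tfrac12 .
\end{equation}
The symbol $H_pG$ belongs to $S^{1/4}_{1,0}$. The operator $X$ with domain $\cD = \{u \in \cH : Xu \in \cH\}$ is closed, $C^\infty(M)$ is a core, and $z - X$ is invertible for $\re z$ large \cite[Theorem 1.4, \S 3 and Lemma A.1]{FS11}. Operator norms and traces are taken on $\cH$ unless stated otherwise.

We need to multiply by functions of finite regularity. From now on,
\[
r = 20N .
\]

\begin{lemma}\label{lemma:multiplier}
For $w \in C^r(M)$, we have $\n{\Theta w \Theta^{-1} - w}_{H^{-1/4} \to L^2} \leq C\n{w}_{C^r}$. In particular, $w$ acts on $\cH$ with norm at most $C \n{w}_{C^r}$, and $w$ preserves $\cD$ if $w \in C^{r+1}(M)$.
\end{lemma}

\begin{proof}
A Littlewood--Paley decomposition in charts gives $w = \sum_{k \geq 0} w_k$, with $\n{w_k}_{C^l} \leq C_l 2^{k(l-r)}\n{w}_{C^r}$ for every $l$. Since $r > 17N+8$, it is enough to prove the following: if $h \in (0,1]$ and $\n{v}_{C^l} \leq C_l h^{-l}$ for every $l$, then $[\Theta,v]\Theta^{-1} : H^{-1/4} \to L^2$ has norm $\cO(h^{-17N-8})$.

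Let $\varphi \in C_c^\infty(\mathbb{R})$ be equal to $1$ near $0$. Put $J = \operatorname{Op}(\varphi(h^8|\xi|))$, for a left quantization with $\operatorname{Op}(1) = I$. The symbols $v(x)(1 - \varphi(h^8|\xi|))$ are bounded in $S^0_{1,1/8}$, because $h^{-1} \leq C|\xi|^{1/8}$ on their supports. By the calculus of type $(7/8,1/8)$, the operators $[\Theta,v(I-J)]\Theta^{-1}$ form a bounded family of order $-3/4$. On the other hand, $vJ : H^{-N-1} \to H^N$ has norm $\cO(h^{-N}h^{-8(2N+1)})$. The same bound follows for $vJ$ and $\Theta vJ\Theta^{-1}$ as operators from $H^{-1/4}$ to $L^2$.
\end{proof}

\subsection{Detailed results}

We say that $(\epsilon_j)$ is \emph{admissible of order $k$} if it is positive and non-increasing, satisfies \eqref{eq:small}, and if $\sum_j \epsilon_j \n{e_j}_{C^l} < \infty$ for every integer $l \leq k$. For $x \geq 1$, write $\epsilon(x) = \epsilon_{\lceil x \rceil}$.

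\begin{theorem}\label{theorem:resolvent}
There is a structural constant $L \geq 1$ with the following property. Let $V_0 \in C^\infty(M,\mathbb{R})$, let $A \geq 2 + \n{V_0}_\infty$, and let $(\epsilon_j)$ be admissible of order $LA$. Let $\bX$ be one of the operators
\[
(1+\eta)^{-1}X, \qquad (1+\bar\eta)^{-1}X, \qquad X + V_0 + \eta .
\]
There is $N \leq LA$ such that, for every $\omega$, the resolvent of $\bX : \cD \to \cH_N$ is meromorphic on $\{\re z > -A-2\}$. Its set of poles $\res$ has $\cO(T^L)$ elements in $\{|\re z| \leq A,\ |z| \leq T\}$. Almost surely, there is $C>0$ such that
\begin{equation}\label{eq:resolvent}
\n{(z - \bX)^{-1}} \leq \frac{C \brac{z}^{LA}}{\epsilon(\brac{z}^L)\, \varrho(z)} \qquad \textup{for } |\re z| \leq A,
\end{equation}
where $\varrho(z) = \min(1,\dist(z,\res))$. In particular, the poles in this strip are simple, and their residues satisfy $\n{\Pi_\lambda} \leq C\brac{\lambda}^{LA}/\epsilon(\brac{\lambda}^L)$.
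\end{theorem}

By Lemma \ref{lemma:basic} below, the matrix elements of $(z-\bX)^{-1}$ are Laplace transforms of (weighted) correlations. So $\res$ is the set of resonances in the half-plane. The exponent inside $\epsilon(\cdot)$ does not depend on $A$, which is what allows Gevrey perturbations.

The regularity required of an observable is measured along the unperturbed flow.

\begin{definition}
For $f \in C^\infty(M)$, $l \in \mathbb{N}$ and $E$ large, let $k_{f,l}(E)$ be the largest integer $k \leq E$ such that
\[
i!^3 \max_{0 \leq a \leq i} \n{X^a f}_{C^l} \leq E^{i/4} \qquad \textup{for } 1 \leq i \leq k .
\]
We say that $f$ is \emph{$\epsilon$-regular} if $|\log \epsilon(E^{2L})| = o(k_{f,l}(E)\log E)$ as $E \to + \infty$, for every $l$.
\end{definition}

\begin{theorem}\label{theorem:expansion}
Let $A > 0$, and let $(\epsilon_j)$ be admissible of order $L(A + 2 + \n{V_0}_\infty)$, with $V_0 = 0$ in the case of time changes. Almost surely, for every $\epsilon$-regular $f$ and every $g \in C^\infty(M)$, the correlation functions of Theorems \ref{theorem:time_change} and \ref{theorem:gibbs} have expansions of depth $A$.
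\end{theorem}

\begin{proof}[Proof of Theorems \ref{theorem:time_change} and \ref{theorem:gibbs} from Theorem \ref{theorem:expansion}]
Admissibility follows from \eqref{eq:weyl}. In cases (a) and (b) it holds to every order, so we may intersect the almost sure events over integer values of $A$. It remains to check that the elements of $\mathcal{F}$ are $\epsilon$-regular. Notice that $k_{f,l}(E) \to +\infty$, uniformly for $f$ in a bounded subset of $C^\infty(M)$. This settles (c).

In case (b), the map $(t,x) \mapsto f(\phi_t(x))$ is $s$-Gevrey, so $\n{X^af}_{C^l} \leq C^{a+1}a!^s$. Hence $k_{f,l}(E) \geq C^{-1}E^{1/(4s+12)}$, and any $\alpha < 1/(2L(4s+12))$ works.

In case (a), a diagonal argument gives a non-decreasing function $\kappa \geq 0$, tending to $+\infty$, with $\kappa(E) = o(k_{f,l}(E))$ for all $f \in \mathcal{F}$ and all $l$. If $\kappa_j \leq \kappa(\log j)$, then $|\log\epsilon(E^{2L})| = \cO(\kappa(E)\log E)$, as required.
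\end{proof}

\section{Determinants for complex potentials}\label{section:determinant}

In \S\ref{subsection:construction} and \S\ref{section:key}, the integer $N$ is fixed and $E$ is larger than a threshold that depends on $N$. The constants $C$ may depend on $N$, but not on $E$ or $W$. We write $E^{\cO(N)}$ for $E^{L'N}$ with $L'$ structural. A constant $C$ can always be absorbed in such a factor.

\subsection{Construction of the determinant}\label{subsection:construction}

For a complex function $W$, put $P_W = W - X : \cD \to \cH$. Define
\[
\mathcal{W}_E = \{W \in C^r(M) : \re W \geq -cN,\ \n{W}_{C^r} \leq E\}, \qquad K = E^4\, \Theta^{-1} \mathbf{1}_{\{\Lambda \leq E^8\}} \Theta .
\]
The operator $K$ has norm $E^4$ and rank at most $CE^{8n}$.

\begin{lemma}\label{lemma:fredholm}
For $W \in \mathcal{W}_E$, the operator $P_W + K$ is invertible, and its inverse $R^0_W$ satisfies $\n{R_W^0} \leq 1$.
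\end{lemma}

\begin{proof}
Let $u \in C^\infty(M)$ and $\widetilde K = \Theta K\Theta^{-1}$. By \eqref{eq:conjugation} and Lemma \ref{lemma:multiplier},
\begin{equation}\label{eq:v}
v := \Theta(P_W+K)\Theta^{-1}u = (-X + B + W + B_W + \widetilde K)u,
\end{equation}
where $\n{B_Wu}_0 \leq CE\n{u}_{-1/4}$. By \eqref{eq:escape}, we have $NH_pG + Cp^2\brac{\xi}^{-2} \geq 4cN$ for large $|\xi|$. The sharp G\aa rding inequality gives
\[
\re(Bu,u) + C\n{Xu}_{-1}^2 \geq 4cN\n{u}_0^2 - C\n{u}_{-1/4}^2 .
\]
Moreover, $\re(Wu,u) \geq -cN\n{u}_0^2$ and $|\re(Xu,u)| \leq \frac14 cN \n{u}_0^2$. We pair \eqref{eq:v} with $u$ and use $cN \geq 4$ to get
\begin{equation}\label{eq:energy}
5\n{u}_0^2 + (\widetilde Ku,u) \leq \n{v}_0\n{u}_0 + C\n{Xu}_{-1}^2 + CE^2\n{u}_{-1/4}^2 .
\end{equation}
Equation \eqref{eq:v} also gives $\n{Xu}_{-1/4} \leq \n{v}_0 + CE^4\n{u}_0$. Splitting the spectrum of $\Lambda$ at $E^6$, we find
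\begin{align*}
\n{Xu}_{-1} &\leq E^{-9/2}\n{Xu}_{-1/4} + E^{3/2}\n{Xu}_{-5/4} \\
&\leq E^{-9/2}\n{v}_0 + CE^{-1/2}\n{u}_0 + CE^{3/2}\n{u}_{-1/4}.
\end{align*}
Splitting it at $E^8$, we find $\n{u}_{-1/4}^2 \leq E^{-4}((\widetilde Ku,u) + \n{u}_0^2)$. The last two terms in \eqref{eq:energy} are therefore at most $CE^{-1}(\n{v}_0^2 + \n{u}_0^2 + (\widetilde Ku,u))$. For large $E$ we get $4\n{u}_0^2 \leq \n{v}_0\n{u}_0 + \n{v}_0^2$, hence $\n{u}_0 \leq \n{v}_0$. Since $C^\infty(M)$ is a core,
\[
\n{u}_{\cH} \leq \n{(P_W+K)u}_{\cH} \qquad \textup{for } u \in \cD,\ W \in \mathcal{W}_E .
\]
If $W$ is a large constant, independent of $E$, then $P_W$ is invertible. So $P_W+K$ is injective and Fredholm of index $0$, hence invertible. As $\mathcal{W}_E$ is convex, the continuity method gives invertibility for all $W \in \mathcal{W}_E$.
\end{proof}

It follows that $P_W$ is Fredholm of index $0$ for every $W \in C^r(M)$ with $\re W \geq -cN$. For $W \in \mathcal{W}_E$, we define
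\[
F_E(W) = \det(I - KR_W^0).
\]
This function is holomorphic along holomorphic families in $\mathcal{W}_E$. Since $P_W = (I - KR^0_W)(P_W+K)$, it vanishes exactly when $P_W$ is not invertible. When $P_W$ is invertible, we put
\[
R_W = P_W^{-1}, \qquad S_W = R_W - R_W^0 = R_WKR_W^0 = R_W^0KR_W .
\]
The operator $S_W$ has rank at most $CE^{8n}$. Using $R^0_W(I-KR_W^0)^{-1} = R_W$, we see that the derivative of $F_E$ in a direction $V \in C^r(M)$ satisfies
\begin{equation}\label{eq:derivative}
\frac{\dd F_E(W)\cdot V}{F_E(W)} = \tr\big((I-KR_W^0)^{-1}KR_W^0VR_W^0\big) = \tr(VS_W).
\end{equation}
For a bounded operator $T$ on $\cH$, let
\[
|T|_* = \sup\big\{|\brac{Ta,b}| : a,b \in C^\infty(M),\ \n{a}_{C^{2r}} \leq 1,\ \n{b}_{C^{2r}} \leq 1\big\}.
\]
Notice that $|T|_* \leq C\n{T}$.

\begin{lemma}\label{lemma:basic}
Let $W \in \mathcal{W}_E$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $P_W$ is invertible, then $\n{R_W} \leq E^{\cO(N)}(1 + |R_W|_*)$.
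\item If $\min \re W > 0$, then $P_W$ is invertible, and $R_Wa = \int_0^\infty e^{-I_tW} a\circ\phi_t\,\dd t$ for $a \in C^r(M)$.
\item We have $\log|F_E(W)| \leq E^{8n+1}$. If $\re W \geq \frac12$, then $\log|F_E(W)| \geq -E^{8n+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $R_W = R_W^0 + R_W^0KR_W^0 + R_W^0(KR_WK)R_W^0$. In the basis $(e_j)$, the non-zero entries of $\Theta KR_WK\Theta^{-1}$ are among the numbers $E^8\brac{R_W\Theta^{-1}e_i,\Theta^\top e_j}$ with $\nu_i,\nu_j \leq E^8$. By Sobolev embedding, the $C^{2r}$ norms of $\Theta^{-1}e_i$ and $\Theta^\top e_j$ are at most $CE^{8(2r+n+N)}$. This proves (i).

(ii) If $\re z$ is large, then $u = \int_0^\infty e^{-zt-I_tW}a\circ\phi_t\,\dd t$ belongs to $C^r(M) \subseteq \cD$ by \eqref{eq:growth}, and $P_{W+z}u = a$. Thus $P_{W+z}$ is Fredholm of index $0$ with dense range, hence invertible. By analytic Fredholm theory, $z \mapsto R_{W+z}$ is meromorphic on $\{\re z > -\min\re W\}$. For smooth $b$, the function $\brac{R_{W+z}a,b}$ agrees for large $\re z$ with an integral that is holomorphic on this half-plane. So they agree everywhere. Since smooth functions are dense in $\cH$, the family $R_{W+z}$ has no pole, and we may take $z=0$.

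(iii) An operator $T$ of rank $k$ satisfies $|\det(I+T)| \leq (1+\n{T})^k$. This gives the upper bound. If $\re W \geq \frac12$, then $|R_W|_* \leq 2$ by (ii), so $\n{R_W} \leq E^{\cO(N)}$ by (i). We conclude with $F_E(W)^{-1} = \det(I + KR_W)$.
\end{proof}

The next lemma is the core of the paper. Its proof is postponed to \S\ref{section:key}.

\begin{lemma}\label{lemma:key}
There is a structural constant $d$ such that the following holds. Let $W \in C^{2r}(M)$ satisfy $|\re W| \leq cN$ and $\n{W}_{C^{2r}} \leq E$. If $P_W$ is invertible, then
\[
\n{R_W} \leq E^{\cO(N)}\Big(1 + \max_{j \leq E^d}|\tr(e_jS_W)|\Big).
\]
\end{lemma}

\subsection{Random perturbations}

\begin{proof}[Proof of Theorem \ref{theorem:resolvent}]
Let $N$ be the smallest allowed integer with $cN \geq 4A$. For $L$ large enough we have $2r \leq LA$, so $\sum_j \epsilon_j\n{e_j}_{C^{2r}} < \infty$. We begin with the first and third operators. Put
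\begin{align*}
W(z,\omega) &= z(1+\eta), & \beta(z) &= z & &\textup{if } \bX = (1+\eta)^{-1}X,\\
W(z,\omega) &= z - V_0 - \eta, & \beta(z) &= -1 & &\textup{if } \bX = X+V_0+\eta.
\end{align*}
Then $\partial_{\omega_j}W = \beta(z)\epsilon_je_j$. The resolvent of $\bX$ is $R_W(1+\eta)$ in the first case and $R_W$ in the second. If $\re z > -A-2$, then $\re W \geq -3A$. So the resolvent is meromorphic on this half-plane, by analytic Fredholm theory and Lemma \ref{lemma:basic}(ii).

Consider the rectangles
\[
D = \{|\re z| < A+2,\ |\im z| < 3\}, \qquad D' = \{|\re z| \leq A,\ |\im z| \leq 1\}.
\]
For $k \in \mathbb{Z}$, let $E_k = E_*(1+|k|)$. We choose the integer $E_*$ so large that the lemmas above apply and that, for all $k$, $j$, $\omega$ and $z \in D+ik$,
\[
\n{W(z,\omega)}_{C^{2r}} \leq E_k - 1, \qquad \n{\beta(z)\epsilon_je_j}_{C^{2r}} \leq E_k/8 .
\]
For these $z$ we have $|\re W(z,\omega)| \leq 3A$. We also have $\re W(A+ik,\omega) \geq 1$. On $D+ik$, we use the objects of \S\ref{subsection:construction} with $E = E_k$. The poles in $D+ik$ are the zeros of $z \mapsto F_{E_k}(W(z,\omega))$. By Lemmas \ref{lemma:basic}(iii) and \ref{lemma:one_variable}, there are at most $CE_k^{8n+1}$ of them in $D'+ik$. This proves the counting bound.

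Now define the random variables
\[
Y_{j,k} = \sup_{z \in (D'+ik)\setminus\res} \varrho(z)\,|\beta(z)|\,\epsilon_j\,|\tr(e_jS_{W(z,\omega)})| .
\]
They are measurable, since the supremum can be taken over a countable dense set. Cut $[-1,1]$ into $E_k$ intervals of equal length. We condition on $(\omega_i)_{i \neq j}$ and on the interval that contains $\omega_j$. If $\omega^*$ is the midpoint of this interval, then $\omega_j = \omega^* + \zeta/E_k$ with $\zeta$ uniform on $[-1,1]$.

We let $\zeta$ vary in the complex disk $\{|\zeta| < 4\}$. Then $W$ stays within $\frac12$ of its value at $\zeta = 0$ in the $C^{2r}$ norm. Hence $F(z,\zeta) = F_{E_k}(W(z+ik,\omega))$ is holomorphic on $D \times\{|\zeta|<4\}$. By Lemma \ref{lemma:basic}(iii), it satisfies the hypotheses of Lemma \ref{lemma:two_variables} with $z_0 = A$ and $\mathsf{B} = E_k^{8n+1}$. By \eqref{eq:derivative}, we have $\partial_\zeta F/F = E_k^{-1}\beta\,\epsilon_j\tr(e_jS_W)$. So Lemma \ref{lemma:two_variables} gives
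\[
\mathbb{E}\big[Y_{j,k}^{1/2}\big] \leq CE_k^{8n+2},
\]
with $C$ independent of $j$ and $k$. The sum $\sum_k\sum_{j \leq E_k^d}E_k^{-d-8n-4}Y_{j,k}^{1/2}$ therefore has finite expectation. Almost surely, there is $C$ such that $Y_{j,k} \leq CE_k^{2d+16n+8}$ for all $k$ and all $j \leq E_k^d$. Lemma \ref{lemma:key} then yields
\[
\varrho(z)\,|\beta(z)|\n{R_{W(z,\omega)}} \leq CE_k^{\cO(N)}/\epsilon(E_k^d) \qquad \textup{for } z \in (D'+ik)\setminus \res .
\]
For all but finitely many $k$, we have $E_k^d \leq \brac{z}^{d+1}$ on $D'+ik$. This proves \eqref{eq:resolvent}, except near $z=0$ when $\beta(z) = z$. In that case, Lemma \ref{lemma:basic}(ii) gives $|R_{W(z,\omega)}|_* \leq 2/z$ for $z>0$. So the pole at $0$ is at most simple, and \eqref{eq:resolvent} also holds near $0$.

Finally, $\bar\eta = \eta + Xh$ with $h = \int\chi(t)I_t\eta\,\dd t \in C^{2r}(M)$. Hence
\[
P_{z(1+\bar\eta)} = e^{zh}P_{z(1+\eta)}e^{-zh}.
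\]
By Lemma \ref{lemma:multiplier}, the operators $e^{\pm zh}$ preserve $\cD$ and have norm $\cO(\brac{z}^r)$ for $|\re z| \leq A$. The result for $(1+\bar\eta)^{-1}X$ follows, with a larger $L$.
\end{proof}

\section{Recovering the resolvent from its diagonal}\label{section:key}

This section is devoted to Lemma \ref{lemma:key}. Put $q_+ = 0$, $q_- = \Div X$ and $X_\pm = X + q_\pm$. As in \S\ref{section:determinant}, the operators $z - X_\pm$ are Fredholm on $\{\re z > -cN/2\}$, with meromorphic inverses. For smooth $a,b$ and large $\re z$, Lemma \ref{lemma:basic}(ii) and a change of variables give
\begin{align*}
\brac{(z-X_+)^{-1}a,b} &= \int_0^\infty e^{-zt}\brac{a\circ\phi_t,b}\dd t, \\
\brac{(z-X_-)^{-1}a,b} &= \int_0^\infty e^{-zt}\brac{a,b\circ\phi_{-t}}\dd t .
\end{align*}
The right-hand sides are holomorphic and $\cO(1/\re z)$ on $\{\re z>0\}$. So $X_\pm$ has no spectrum there, and the pole at $0$ is at most simple. We multiply by $z$, let $z \downarrow 0$, and use the almost everywhere convergence of time averages. We find that the residues $\Pi_\pm$ at $0$ satisfy
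\begin{equation}\label{eq:projectors}
\Pi_+a = \mu_+(a)\,1, \qquad \Pi_-a = \brac{a,1}\mu_- .
\end{equation}
By density, the first formula holds for $a \in C^r(M)$, the second holds for $a \in \cH$, and $\Pi_+$ maps $\cH$ to constants.

Our time averages are the powers of
\[
Q_\pm = \sigma(\sigma - X_\pm)^{-1}, \qquad \sigma = 4(cN + \varkappa r).
\]
Notice that $\sigma/N$ is structural.

\begin{lemma}\label{lemma:averages}
We have $Q_\pm^m \to \Pi_\pm$ in norm. There are a structural $\theta \in (0,1)$ and polynomials $\pi_\pm$, depending on $N$, such that the operators $U_m^\pm = \pi_\pm(Q_\pm)Q_\pm^m$ satisfy
\[
\n{U_m^\pm - \Pi_\pm} \leq C\theta^m .
\]
Moreover, there is $\gamma > 0$ such that $\Pi_+\Pi_-u = \gamma\brac{u,1}1$ for every $u \in \cH$.
\end{lemma}

\begin{proof}
The non-zero spectrum of $Q_\pm$ is the image of the spectrum of $X_\pm$ by $z \mapsto \sigma/(\sigma-z)$. Apart from the isolated simple eigenvalue $1$, it lies in the open unit disk. This proves the first claim.

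Fix a structural $\theta$ with $\sigma/(\sigma+cN/2) < \theta < 1$. Points of modulus at least $\theta$ come from the disk $\{|z-\sigma| \leq \sigma/\theta\}$, which is a compact subset of $\{\re z > -cN/2\}$. So the spectrum of $Q_\pm$ has finitely many such points, and they are eigenvalues of finite multiplicity. Choose $\pi_\pm$ with $\pi_\pm(1) = 1$ and vanishing at each of the other ones to the order of its multiplicity. The second claim follows from the spectral radius formula.

By \eqref{eq:projectors}, the formula for $\Pi_+\Pi_-$ holds with $\gamma = \brac{\Pi_+\Pi_-1,1}$. We must show that $\gamma > 0$. By Lemma \ref{lemma:basic}(ii) and \eqref{eq:growth}, the function
\[
Q_-^m1 = \int_0^\infty \frac{\sigma^mt^{m-1}e^{-\sigma t}}{(m-1)!}\Jac\phi_t\,\dd t
\]
belongs to $C^r(M)$. Hence $\gamma = \lim_m\mu_+(Q_-^m1) \geq \inf_{t \geq 0}\mu_+(\Jac\phi_t)$. Finally, \eqref{eq:comparison} with $V = 0$ and $w = \Div X$ gives $\mu_+(\Jac\phi_t) \asymp \int_M\Jac\phi_t\,\dd x = 1$.
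\end{proof}

We now show that the averages act as multiplications modulo $P_W$. In the following statement, functions are identified with multiplication operators.

\begin{lemma}\label{lemma:commutation}
Let $W \in C^{2r}(M)$ satisfy $|\re W| \leq cN$ and $\n{W}_{C^{2r}} \leq E$. Let $a,b$ lie in the unit ball of $C^{2r}(M)$, and let $m \geq 1$. There are $V \in C^{2r}(M)$ and a bounded operator $\mathcal{E}$ on $\cH$ such that
\[
a\,U_m^+U_m^-\,b = V + \mathcal{E}P_W \ \textup{ on } \cD, \qquad \n{V}_{C^{2r}} + \n{\mathcal{E}} \leq C4^mE^{4r}.
\]
\end{lemma}

\begin{proof}
Fix a sign and drop it from the notation. Consider the semigroup $\mathcal{L}_tb = e^{I_t(W+q)}\,b\circ\phi_t$. Since $\re(W+q) \leq 2cN$, estimate \eqref{eq:growth} gives $\n{\mathcal{L}_t}_{C^{2r}\to C^{2r}} \leq CE^{2r}e^{\sigma t/2}$. Let $T = \sigma\int_0^\infty e^{-\sigma t}\mathcal{L}_t\,\dd t$. Then $(\sigma - X - q - W)Tb = \sigma b$, and
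\[
\n{T^k}_{C^{2r}\to C^{2r}} \leq CE^{2r}\int_0^\infty\frac{\sigma^kt^{k-1}}{(k-1)!}e^{-\sigma t/2}\,\dd t = C2^kE^{2r}.
\]
Put $b_k = T^kb$. For $u \in \cD$, we have $b_{k+1}u \in \cD$, and the Leibniz rule gives
\[
(\sigma - X - q)(b_{k+1}u) = \sigma b_ku + b_{k+1}P_Wu .
\]
In other words, $Q\,b_k = b_{k+1} - \sigma^{-1}Q\,b_{k+1}P_W$ on $\cD$. By induction,
\[
Q^k\,b = b_k - \sigma^{-1}\sum_{i=1}^kQ^{k-i+1}\,b_i\,P_W .
\]
The powers of $Q$ are bounded, and $U_m$ is a fixed linear combination of $Q^m,\dots,Q^{m+\deg\pi}$. By Lemma \ref{lemma:multiplier}, for every $b \in C^{2r}(M)$ we can therefore write
\[
U_m\,b = b' + \mathcal{E}'P_W, \qquad \n{b'}_{C^{2r}} + \n{\mathcal{E}'} \leq C2^mE^{2r}\n{b}_{C^{2r}} .
\]
We apply this to $U_m^-$ and $b$, then to $U_m^+$ and $b'$, and we multiply on the left by $a$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:key}]
Write $S = S_W$. Its range lies in $\cD$, and $P_WS = KR_W^0$. The trace norms of $S$ and $P_WS$ are at most $CE^{8n}\n{S}$ and $CE^{8n+4}$ respectively. By Lemmas \ref{lemma:fredholm} and \ref{lemma:basic}(i), there is a structural $L_1$ with
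\begin{equation}\label{eq:recover}
\n{S} \leq E^{L_1N}(1+|S|_*).
\end{equation}

Let $a,b$ be as in the definition of $|S|_*$. By Lemma \ref{lemma:averages}, the operator $a\Pi_+\Pi_-bS$ is $u \mapsto \gamma\brac{Su,b}a$. Its trace is $\gamma\brac{Sa,b}$. With $V$ and $\mathcal{E}$ from Lemma \ref{lemma:commutation}, we obtain
\[
\gamma\brac{Sa,b} = \tr(VS) + \tr(\mathcal{E}P_WS) + \tr\big(a(\Pi_+\Pi_- - U_m^+U_m^-)bS\big).
\]
For $\Gamma \geq 1$, write $V = \sum_{\nu_j \leq \Gamma}\brac{V,e_j}e_j + V'$. The sum has at most $C\Gamma^n$ terms, and
\[
\n{V'}_{C^r} \leq C\n{V'}_{r+n} \leq C\Gamma^{n-r}\n{V}_{C^{2r}} \leq C\Gamma^{-N}\n{V}_{C^{2r}} .
\]
We estimate $\tr(V'S)$ with Lemma \ref{lemma:multiplier} and take the supremum over $a$ and $b$. This gives
\begin{equation}\label{eq:absorb}
\begin{split}
|S|_* \leq{}& CE^{8n}\big(\theta^m + 4^mE^{4r}\Gamma^{-N}\big)\n{S} \\
&+ C4^mE^{4r}\Big(E^{8n+4} + \Gamma^n\max_{\nu_j\leq\Gamma}|\tr(e_jS)|\Big).
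\end{split}
\end{equation}

Take $m = \lceil L_2N\log E\rceil$, with $L_2$ structural and such that $\theta^m \leq E^{-(L_1+9)N}$. Then $4^mE^{4r} \leq E^{\cO(N)}$. Next take $\Gamma = E^{L_3}$, with $L_3$ structural and such that $4^mE^{4r}\Gamma^{-N} \leq E^{-(L_1+9)N}$. We insert \eqref{eq:absorb} in \eqref{eq:recover}. Since $n \leq N$, the coefficient of $\n{S}$ on the right is at most $CE^{-N} \leq \frac12$, so this term can be absorbed. The other coefficients are at most $E^{\cO(N)}$. As $\n{R_W} \leq 1 + \n{S}$, the lemma follows with $d = nL_3+1$.
\end{proof}

The proof of Theorem \ref{theorem:resolvent} is now complete.

\section{Expansion of correlations}\label{section:expansion}

We first carry out the contour deformation in an abstract setting.

\begin{lemma}\label{lemma:contour}
Let $\bX$ be a closed operator on $\cH$ whose resolvent $\mathcal{R}(z)$ is meromorphic near the strip $\Sigma = \{-A-1 \leq \re z \leq 1\}$ and holomorphic for $\re z > 0$. Assume that the number of poles in $\Sigma \cap \{|z| \leq T\}$ grows at most polynomially. Assume that $\n{\mathcal{R}(z)} \leq \Omega(|z|)/\varrho(z)$ on $\Sigma$, for a non-decreasing function $\Omega$.

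Let $u$ lie in the domain of every power of $\bX$. Assume that, for large $E$, there is an integer $k(E) \geq 1$ such that
\begin{equation}\label{eq:regular}
\n{\bX^iu}_{\cH} \leq CE^{i/2} \ \textup{ for } 1 \leq i \leq k(E), \qquad \Omega(E)E^{-k(E)/2} = \cO(E^{-\infty}).
\end{equation}
Let $v \in \cH^*$, and let $\mathcal{C}$ be a bounded continuous function on $[0,+\infty)$ whose Laplace transform is $v(\mathcal{R}(z)u)$ for $\re z$ large. Then $\mathcal{C}$ has an expansion of depth $A$, with $c_\lambda = v(\Pi_\lambda u)$.
\end{lemma}

\begin{proof}
The poles in $\Sigma$ are simple. Letting $z$ tend to a pole $\lambda \neq 0$ along the segment $[0,\lambda]$ gives $\n{\Pi_\lambda} \leq \Omega(|\lambda|)$. We have $\Pi_\lambda u = \lambda^{-k}\Pi_\lambda\bX^ku$ for every $k$. With $k = k(|\lambda|)$, we get $c_\lambda = \cO(|\lambda|^{-\infty})$.

Choose $q$ such that $\sum_\lambda\brac{\lambda}^{-q} < \infty$, the sum being over the poles in $\Sigma$. By the Borel--Cantelli lemma, almost every $A' \in (A,A+\frac12)$ satisfies $|\re\lambda+A'| \geq C^{-1}\brac{\lambda}^{-q}$ for some $C$ and all these poles. Fix such an $A'$. Then $\varrho(z) \geq C^{-1}\brac{z}^{-q}$ on the lines $\re z = -A'$ and $\re z = 1$. By the pigeonhole principle, the same bound holds on horizontal segments that join these lines at heights $\pm T_l$, for some sequence $T_l \to +\infty$.

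For large $z$ on these lines and segments, we use the identity
\[
\mathcal{R}(z)u = \sum_{i=0}^{k-1}z^{-i-1}\bX^iu + z^{-k}\mathcal{R}(z)\bX^ku, \qquad k = k(|z|).
\]
Together with \eqref{eq:regular}, it shows that
\[
H(z) := v(\mathcal{R}(z)u) - \frac{v(u)}{z+A+2} = \cO(|z|^{-3/2}).
\]
By analytic continuation, $H$ is the Laplace transform of $\mathcal{C}(t) - v(u)e^{-(A+2)t}$ on $\{\re z > 0\}$. We invert the transform on $\re z = 1$ and move the contour. For $t > 0$, this gives
\[
\mathcal{C}(t) = v(u)e^{-(A+2)t} + \sum_{\re\lambda>-A'}c_\lambda e^{\lambda t} + \frac{1}{2\pi i}\int_{\re z = -A'}e^{zt}H(z)\,\dd z .
\]
The integral is $\cO(e^{-A't})$. The series converges absolutely, so the terms with $\re\lambda \leq -A$ contribute $\cO(e^{-At})$.
\end{proof}

For Theorem \ref{theorem:gibbs}, we need to express $\mu_V$ in terms of leading resonant states. Results of this kind are proved in \cite{GL08,Hum24}. We include a short argument that covers potentials of finite regularity.

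\begin{lemma}\label{lemma:gibbs}
Let $V \in C^r(M)$ be real, with $2\n{V}_\infty < cN$, and let $\bX = X+V-\lambda_V$. Then $\bX$ has no spectrum in $\{\re z>0\}$. There are $u_0 \in \cD$ and $v_0 \in \cH^*$ such that $\bX u_0 = 0$ and $v_0(fu_0) = \mu_V(f)$ for all $f \in C^r(M)$.
\end{lemma}

\begin{proof}
The resolvent $\mathcal{R}(z)$ of $\bX$ is meromorphic near $\{\re z \geq 0\}$. Let $\nu^t = e^{I_tV-\lambda_Vt}\dd x$. By \eqref{eq:comparison}, we have $\nu^t(1) \asymp 1$. For $a,b,f \in C^r(M)$ and $\re z$ large, Lemma \ref{lemma:basic}(ii) and \eqref{eq:growth} give
\[
\brac{\mathcal{R}(z)a,b} = \int_0^\infty e^{-zt}\nu^t(b\cdot a\circ\phi_t)\,\dd t, \qquad \brac{\mathcal{R}(z)f\mathcal{R}(z)1,1} = \int_0^\infty e^{-zt}\nu^t(I_tf)\,\dd t .
\]
The first formula shows that there is no pole in $\{\re z>0\}$, and both formulas extend to this half-plane. It also shows that $0$ is a simple pole, whose residue $\Pi$ satisfies $\brac{\Pi1,1} > 0$.

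Put $u_0 = \Pi1$ and $v_0(u) = \brac{\Pi u,1}/\brac{\Pi1,1}$. Then $\bX u_0 = 0$ and $v_0(u_0) = 1$. Suppose that $\mu_V(f) = 0$. By \eqref{eq:comparison} and the ergodic theorem, $|\nu^t(I_tf)| \leq C\mu_V(1+|I_tf|) = o(t)$. We multiply the second formula by $z^2$ and let $z \downarrow 0$, which gives $v_0(fu_0) = 0$. The lemma follows by linearity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:expansion}]
We apply Theorem \ref{theorem:resolvent} with $A_1 = A+2+\n{V_0}_\infty$ in place of $A$, and we fix $\omega$ such that \eqref{eq:resolvent} holds. Put $\tau = 1+\bar\eta$ and $V = V_0+\eta$. Let $\bX$ be $\tau^{-1}X$ or $X+V-\lambda_V$. By Lemmas \ref{lemma:basic}(ii) and \ref{lemma:gibbs}, there is no pole in $\{\re z>0\}$. Since $|\lambda_V| \leq \n{V_0}_\infty+\frac12$, the operator $\bX$ satisfies the hypotheses of Lemma \ref{lemma:contour}, with $\Omega(E) = CE^{2LA_1}/\epsilon(E^{2L})$ for large $E$.

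Let $f$ be $\epsilon$-regular and $k(E) = k_{f,r}(E)$. As $k(E) \to +\infty$, the second condition in \eqref{eq:regular} holds. It remains to choose $u$ and $v$ and to check the first condition.

\emph{Equilibrium states.} Take $u = fu_0$ and $v = v_0(g\,\cdot\,)$. We have $\bX^iu = (X^if)u_0$, so \eqref{eq:regular} follows from Lemma \ref{lemma:multiplier}. For $\re z$ large, the function $f_z = \int_0^\infty e^{-zt}f\circ\phi_t\,\dd t$ is $C^{r+1}$, and $(z-\bX)(f_zu_0) = u$. Hence $v(\mathcal{R}(z)u) = \mu_V(gf_z)$, which is the Laplace transform of the correlation function.

\emph{Time changes.} Take $u = f$. By Lemma \ref{lemma:basic}(ii) and the change of variables $t' = I_t\tau(x)$,
\[
\mathcal{R}(z)f = R_{z\tau}(\tau f) = \int_0^\infty e^{-zt'}f\circ\phi^\omega_{t'}\,\dd t' .
\]
This function is $C^r$ when $\re z$ is large. For the Riemannian volume, we take $v = \brac{\,\cdot\,,g}$. The SRB measure of $\phi^\omega$ is $\tau\mu_+/\mu_+(\tau)$, and for it we take $v = \brac{\Pi_+(g\tau\,\cdot\,),1}/\mu_+(\tau)$, see \eqref{eq:projectors}. In both cases, $v(\mathcal{R}(z)f)$ is the required Laplace transform.

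For $a \geq 1$ we have $X^a\tau = (-1)^a\int\chi^{(a)}(t)\,\eta\circ\phi_t\,\dd t$. Since $\chi$ is $2$-Gevrey, $\n{X^a\tau}_{C^r} \leq C^{a}a!^2$. By induction, $\bX^if$ is a sum of at most $3^ii!$ terms of the form
\[
\pm\,\tau^{-i-l}(X^{a_1}\tau)\cdots(X^{a_l}\tau)\,X^{a_0}f, \qquad a_1,\dots,a_l \geq 1, \quad a_0+\dots+a_l = i .
\]
Indeed, applying $\bX$ to such a term produces $i+2l+1 \leq 3(i+1)$ terms of the same form. Since $C^r(M)$ is a Banach algebra, we get, for $i \geq 1$,
\[
\n{\bX^if}_{C^r} \leq C^{i}\,i!^3\max_{a\leq i}\n{X^af}_{C^r} .
\]
This is at most $E^{i/2}$ if $i \leq k(E)$ and $E \geq C^4$. So \eqref{eq:regular} holds, and Lemma \ref{lemma:contour} applies.
\end{proof}

\appendix

\section{Bounds on logarithmic derivatives}\label{appendix}

In this appendix, $\dd S$ is the area measure on $\mathbb{C}$ and $\mathsf{B} \geq 1$ is a parameter. The constants depend on the domains, but not on $\mathsf{B}$ or on the functions. The first lemma is classical.

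\begin{lemma}\label{lemma:one_variable}
Let $D \subseteq \mathbb{C}$ be bounded, open and convex. Let $z_0 \in D$, and let $D_1 \subseteq D$ be compact. Let $h$ be holomorphic on $D$, with $|h| \leq e^{\mathsf{B}}$ and $|h(z_0)| \geq e^{-\mathsf{B}}$. Then $h$ has at most $C\mathsf{B}$ zeros in $D_1$. Moreover, for every segment $J \subseteq D_1$,
\[
\int_{D_1}\big|\log|h|\big|\,\dd S + \int_J\big|\log|h|\big|\,|\dd z| + \int_J|h'/h|^{1/2}\,|\dd z| \leq C\mathsf{B}.
\]
\end{lemma}

\begin{proof}
Choose convex open sets with $D_1\cup\{z_0\} \subseteq D_2 \Subset D_3 \Subset D$. By Jensen's formula, transported by a Riemann map, the zeros $z_1,\dots,z_k$ of $h$ in $D_2$ satisfy $k \leq C\mathsf{B}$. Write $h = h_0\prod_i(z-z_i)$. The maximum principle on $D_3$ gives $\log|h_0| \leq C\mathsf{B}$ there, and $\log|h_0(z_0)| \geq -C\mathsf{B}$. Harnack's inequality on $D_2$ then gives $|\log|h_0|| + |h_0'/h_0| \leq C\mathsf{B}$ on $D_1$. Each factor $z-z_i$ adds a bounded amount to the three integrals.
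\end{proof}

The second lemma also controls the speed of each zero as a real parameter varies. Its second step is a B\'ezout estimate on average, in the spirit of \cite{LG86}.

\begin{lemma}\label{lemma:two_variables}
Let $D$ be an open rectangle, $z_0 \in D$, and $D' \subseteq D$ compact. Let $F$ be holomorphic on $D\times\{|\zeta|<4\}$, with $|F| \leq e^{\mathsf{B}}$ and $|F(z_0,\zeta)| \geq e^{-\mathsf{B}}$ for all $\zeta$. Let $Z_\zeta$ be the set of zeros of $F(\cdot,\zeta)$, and put
\[
Y(\zeta) = \sup_{z\in D'\setminus Z_\zeta}\min(1,\dist(z,Z_\zeta))\left|\frac{\partial_\zeta F(z,\zeta)}{F(z,\zeta)}\right| .
\]
Then $\int_{-1}^1Y(\zeta)^{1/2}\,\dd\zeta \leq C\mathsf{B}$.
\end{lemma}

\begin{proof}
Choose compact rectangles $D_1,D_2 \subseteq D$ with $D'$ in the interior of $D_1$ and $D_1$ in the interior of $D_2$.

\emph{Step 1: a bound on average.} If $F(z,0) \neq 0$, we can apply Lemma \ref{lemma:one_variable} to $F(z,\cdot)$, with base point $0$ and with $\mathsf{B} + |\log|F(z,0)||$ in place of $\mathsf{B}$. We integrate in $z$ and apply the same lemma to $F(\cdot,0)$. This gives
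\begin{equation}\label{eq:average}
\int_{D_1}\int_{-1}^1|\partial_\zeta F/F|^{1/2}\,\dd\zeta\,\dd S(z) \leq C\mathsf{B}.
\end{equation}

\emph{Step 2: the speed of the zeros.} The function $\zeta$ is not constant on any component of the curve $Z = \{F=0\}$, because $F(z_0,\zeta) \neq 0$. So the singular points of $Z$ and the critical points of $\zeta$ on $Z$ form a countable set. We discard the corresponding values of $\zeta$. Near any other point of $Z$, the function $F$ is the product of $(z-\lambda(\zeta))^{m_\lambda}$ by a non-vanishing function, with $\lambda$ holomorphic. We claim that
\begin{equation}\label{eq:speed}
\int_{-1}^1\mathcal{V}(\zeta)\,\dd\zeta \leq C\mathsf{B}^2, \qquad \textup{where } \mathcal{V}(\zeta) = \sum_{\lambda\in Z_\zeta\cap D_1}m_\lambda|\lambda'(\zeta)| .
\end{equation}

Cover $D_1$ by finitely many open disks of radius $\delta$, such that the concentric disks of radius $5\delta$ lie in $D_2$. It is enough to treat one of them, and we translate its center to $0$. For $x \in (-\delta,\delta)$, let $\mathsf{n}(x)$ be the number of points $(\lambda,\zeta) \in Z$ with $|\lambda|<\delta$, $\re\lambda = x$ and $\zeta \in [-1,1]$ not discarded. Each point is counted $m_\lambda$ times. The change of variables formula on each branch gives
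\begin{equation}\label{eq:indicatrix}
\int_{-1}^1\sum_{\lambda \in Z_\zeta,\ |\lambda|<\delta}m_\lambda|\re\lambda'(\zeta)|\,\dd\zeta = \int_{-\delta}^\delta\mathsf{n}(x)\,\dd x .
\end{equation}
The function $F_x(z,\zeta) = \overline{F(2x-\bar z,\bar\zeta)}$ is holomorphic on the bidisk $\{|z|<3\delta,\ |\zeta|<4\}$. It vanishes at every point counted by $\mathsf{n}(x)$.

Let $\varphi \geq 0$ be a smooth function supported in $\{|z|<2\delta,\ |\zeta|<2\}$ and equal to $1$ on $\{|z|\leq\delta,\ |\zeta|\leq1\}$. Let $\mathsf{a}$ be the area measure of $Z$, with multiplicities. By the Poincar\'e--Lelong formula, $2\pi\mathsf{a}$ is the Euclidean Laplacian of $\log|F|$. By Lemma \ref{lemma:one_variable}, the $L^1$ norm of $\log|F|$ on $D_2\times\{|\zeta|<4\}$ is at most $C\mathsf{B}$. Hence $\mathsf{a}(\supp\varphi) \leq C\mathsf{B}$. For each $(z,\zeta) \in \supp\varphi$, Lemma \ref{lemma:one_variable} applied to $F(\cdot,\bar\zeta)$ also gives $\int_{-\delta}^\delta|\log|F_x(z,\zeta)||\,\dd x \leq C\mathsf{B}$. By Fubini's theorem,
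\begin{equation}\label{eq:fubini}
\int_{-\delta}^\delta\int_{\supp\varphi}\big|\log|F_x|\big|\,\dd\mathsf{a}\,\dd x \leq C\mathsf{B}^2 .
\end{equation}
Suppose that the inner integral is finite. Then $F_x$ does not vanish identically on any component of $Z$ in the bidisk that meets $\{\varphi>0\}$. Let $Z'$ be the union of these components, with multiplicities. The Poincar\'e--Lelong formula on their normalizations gives
\[
\mathsf{n}(x) \leq \int_{Z'}\log|F_x|\,\frac{i}{\pi}\partial\bar\partial\varphi \leq C\int_{\supp\varphi}\big|\log|F_x|\big|\,\dd\mathsf{a}.
\]
With \eqref{eq:fubini}, this bounds \eqref{eq:indicatrix} by $C\mathsf{B}^2$. The imaginary parts are treated in the same way after rotating the $z$-plane. This proves \eqref{eq:speed}.

\emph{Step 3: conclusion.} If $\zeta$ has not been discarded, the function
\[
H_\zeta(z) = \frac{\partial_\zeta F(z,\zeta)}{F(z,\zeta)} + \sum_{\lambda\in Z_\zeta\cap D_1}\frac{m_\lambda\lambda'(\zeta)}{z-\lambda}
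\]
is holomorphic in the interior of $D_1$, and $Y(\zeta) \leq \sup_{D'}|H_\zeta| + \mathcal{V}(\zeta)$. The function $|H_\zeta|^{1/2}$ is subharmonic, and the $L^1(D_1)$ norm of the sum over $\lambda$ is at most $C\mathcal{V}(\zeta)$. By the mean value and Cauchy--Schwarz inequalities,
\[
Y(\zeta)^{1/2} \leq C\int_{D_1}|\partial_\zeta F/F|^{1/2}\,\dd S + C\,\mathcal{V}(\zeta)^{1/2}.
\]
We integrate over $[-1,1]$ and use \eqref{eq:average}, \eqref{eq:speed} and the Cauchy--Schwarz inequality once more.
\end{proof}

\end{document}
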